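\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathfrak{A}}
\def\HH{\mathcal{H}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}
\def\Tr{\mathrm{Tr}}
\def\snh{\operatorname{snh}}
\def\qed{$\hfill \blacksquare$}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Traces of Vertex Operators, the Elliptic qKZ Equation\\
and the Order Parameters of the Eight-Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper grows out of a remark in \cite{ES} on the role of the elliptic qKZ equation in statistical mechanics.

In \cite{ES}, P.~Etingof and O.~Schiffmann derived difference equations for twisted traces of quantum intertwiners. One of their goals was to represent solutions of the elliptic qKZ equation by traces, and this was done for formal series in \cite{ESV}. The equation owes its importance to a prediction of Jimbo, Miwa and Nakayashiki \cite{JMN,JM}: it should govern the correlation functions of the ordered eight-vertex model. They write these functions as traces of products of half-infinite transfer matrices (vertex operators) and corner transfer matrices. Their argument assumes that these infinite objects exist and have the required analytic properties. The later works \cite{JKOS,LP} give algebraic constructions of operators with the expected relations, but do not prove that these operators describe the lattice model.

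Two older formulas rest on the same assumptions. Barber and Baxter \cite{BB} conjectured the spontaneous magnetization of the model in 1973, and Baxter and Kelland \cite{BK} conjectured its spontaneous polarization in 1974. The first was derived from corner transfer matrices (see \cite{B2}, Chapter 13), and the second in \cite{JMN}. The computations of the free energy \cite{B1} and of the mass gap \cite{JKM} also use hypotheses, on the distribution of zeros.

Rigorous results are available in special cases. These include the free fermion case and its small perturbations \cite{Ma}, and the six-vertex case, where one can use the Bethe ansatz \cite{IKMT,K,DKKMT} or a loop representation \cite{ADW}. For general weights we know of no earlier proof of the two formulas or of the prediction of \cite{JMN}.

In this paper we prove them in the whole ordered regime. We construct the vertex operators from the lattice model, prove the trace formula, and find the spectrum of the corner transfer matrix. We deduce the elliptic qKZ equation and both order parameters. Along the way we obtain Baxter's free energy and a spectral gap for the XYZ chain.

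The starting point is the inversion relation for transfer matrices \cite{St,KZ}. We show that it holds with an exponentially small error \textit{in operator norm}. Each eigenvalue then has a winding number, which cannot change when the model is deformed to zero temperature. This gives the gap, and the gap gives a Hilbert space for the half-line. The rest follows from a scalar Riemann-Hilbert problem on an annulus. The Bethe ansatz is not used.

\paragraph{Remark.} The error term is described by fusion \cite{KRS}; for the Heisenberg chain it was estimated in the Hilbert-Schmidt norm in \cite{IMP}. The description of states on a half-line by isometries is standard \cite{BJKW}. Our scalar problem is a form of the equation for the two-point function in \cite{JMN}.

\subsection{Notations}

Let $V=\C^2$, with orthonormal basis $v_+,v_-$, matrix units $E_{\alpha\beta}$ and Pauli matrices $\sigma^x,\sigma^y,\sigma^z$. Let $P$ be the permutation of $V\otimes V$, and set $e=v_+\otimes v_++v_-\otimes v_-$.

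Let $\A$ be the norm closure of the algebra of local operators on the chain $\bigotimes_{j\in\Z}V$. Its subalgebras on the sites $j\le0$ and $j\ge1$ are denoted by $\A_-$ and $\A_+$. The \textit{flip} is conjugation by $\sigma^x$ at all sites. We denote by $\Theta$ the antilinear automorphism of $\A$ which combines the reflection $j\mapsto1-j$ with complex conjugation of matrix entries. The ring of even length $L$ has sites $-L/2<j\le L/2$. Scalar products are antilinear in the first argument.

\subsection{Baxter's R-matrix}

We follow \cite{B2}, Chapter 10. Let $I,I'$ be the complete elliptic integrals of modulus $0\le k<1$, let $\snh u=-i\,\mathrm{sn}(iu)$, and fix $0<\lambda<I'$. Set
$$x=e^{-\pi\lambda/2I},\qquad p=e^{-\pi I'/I},\qquad \zeta=e^{-\pi u/2I},\qquad y=\max(x,p^{1/2}/x).$$
Thus $0\le p<x^2<1$ and $y<1$. Define
$$a=\frac{\snh(\lambda-u)}{\snh\lambda},\qquad b=\frac{\snh u}{\snh\lambda},\qquad c=1,\qquad d=k\snh u\,\snh(\lambda-u),$$
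$$R_0(\zeta)=\begin{pmatrix}c&0&0&b\\0&d&a&0\\0&a&d&0\\b&0&0&c\end{pmatrix}.$$
The values $x<\zeta<1$ parametrize the ordered regime $c>a+b+d$. Compared with \cite{JMN} we have reversed the arrows on alternate edges, so that the two ordered states are translation invariant. This amounts to conjugating $PR_0$ by $1\otimes\sigma^x$, and preserves the Yang-Baxter equation
$$R_0^{12}(\zeta_1/\zeta_2)R_0^{13}(\zeta_1)R_0^{23}(\zeta_2)=R_0^{23}(\zeta_2)R_0^{13}(\zeta_1)R_0^{12}(\zeta_1/\zeta_2).$$
We have $R_0(\zeta)R_0(\zeta^{-1})=g(\zeta)$, where $g=1-b^2$. For $p>0$, the matrix $R_0(p^{1/2}\zeta)$ is proportional to $\sigma_1^yR_0(\zeta)\sigma_1^y$.

The function $g$ is even, positive on the unit circle, and has no zeros or poles for $x<|\zeta|<x^{-1}$. Write $\log g=\sum_{n\in\Z}g_n\zeta^n$, so that $g_n=g_{-n}$, and set
$$\log\kappa(\zeta)=\sum_{n\in\Z}\frac{g_n\zeta^n}{1+x^n},\qquad R(\zeta)=R_0(\zeta)/\kappa(\zeta).$$
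Then $R$ is holomorphic for $xy<|\zeta|<y^{-1}$, and $R(1)=P$. Moreover
\begin{equation}\label{E:R}
\begin{gathered}
R(\zeta)R(\zeta^{-1})=1,\qquad R(x/\zeta)=R(\zeta)^{t_1},\\
R(\zeta)^*=R(\bar\zeta),\qquad R(-\zeta)=\sigma^z_1R(\zeta)\sigma^z_1.
\end{gathered}
\end{equation}
In particular $R$ is unitary on the unit circle. We write $\mathbb A$ for the annulus $x\le|\zeta|\le1$.

We will deform the parameters along the path $(sx,s^4p)$, $0\le s\le1$, and keep the letters $x,p,y$ for the deformed values. The sign of $\lambda-I'/2$ is constant for $s>0$. The formula
$$k^{1/2}\snh u=p^{1/4}(\zeta^{-1}-\zeta)\prod_{n\ge1}\frac{(1-p^{2n}\zeta^2)(1-p^{2n}\zeta^{-2})}{(1-p^{2n-1}\zeta^2)(1-p^{2n-1}\zeta^{-2})}$$
shows that $R_0$ is analytic in $s$ up to $s=0$. At that point $a=\zeta$, $b=d=0$ and $\kappa=1$.

\subsection{The spectral flow}

We need one general result on spin chains. Let $h(s)$, $s\in[0,1]$, be a smooth family of self-adjoint operators on $V\otimes V$, and let $H_L(s)=\sum_jh^{j,j+1}(s)$ on the ring.

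\begin{theo}[\cite{HW,BMNS,O}]\label{T:flow}
Suppose that for large $L$ the two lowest eigenvalues of $H_L(s)$ are separated from the others by a gap which is uniform in $s$ and $L$. Then there exist unitaries $U_L(s)$ with the following properties.
\begin{enumerate}
\item $U_L(s)$ maps the span of the two lowest eigenvectors of $H_L(0)$ onto that of $H_L(s)$. It commutes with the common unitary and antiunitary symmetries of the family $H_L(s)$.
\item For local $A$ we have $U_L(s)^*AU_L(s)\to\Gamma_s(A)$ in norm, where $\Gamma_s$ is a strongly continuous family of automorphisms of $\A$ and $\Gamma_0=1$.
\item $\Gamma_s=\mathrm{Ad}(u_s)\circ(\Gamma^-_s\otimes\Gamma^+_s)$, where $\Gamma_s^\pm$ are automorphisms of $\A_\pm$ and $u_s\in\A$ is a norm continuous family of unitaries.
\end{enumerate}
\end{theo}

The third statement is the factorization property of \cite{O}. The bond closing the ring is a boundary term, which does not affect the limit.

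\section{Correlation functions of the eight-vertex model}

\subsection{Definition}

Let $V_\circ$ be an auxiliary copy of $V$. The transfer matrices
$$T_L(\zeta)=\Tr_{V_\circ}\big(R^{\circ,1-L/2}(\zeta)\cdots R^{\circ,L/2}(\zeta)\big)$$
commute with one another, and $T_L(1)$ is the shift. Up to an additive constant, $H_L=T_L(1)^{-1}T_L'(1)$ is the XYZ Hamiltonian
$$-\sum_j\big(J_x\sigma^x_j\sigma^x_{j+1}+J_y\sigma^y_j\sigma^y_{j+1}+J_z\sigma^z_j\sigma^z_{j+1}\big).$$
Up to a positive factor, all couplings with $J_z>J_x>|J_y|$ occur in this way. The case $k=0$ is the massive antiferromagnetic XXZ chain.

For $x<\zeta<1$ and a local operator $A$, set
\begin{equation}\label{E:corr}
\langle A\rangle=\lim_{L\to\infty}\lim_{N\to\infty}\frac{\Tr\,(A\,T_L(\zeta)^N)}{\Tr\,T_L(\zeta)^N}.
\end{equation}
For diagonal $A$, this is the expectation of a function of the arrows in one row, in the limit of large tori.

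\subsection{The main results}

\begin{theo}[Spectrum of the transfer matrix]\label{T:1}
There exist $\theta<1$ and $c_0>0$ such that for large $L$ the following holds. To each joint eigenvalue $\Lambda(\zeta)$ of $T_L(\zeta)$ is attached an even integer $w$, and the value $w$ occurs $2\binom Lw$ times.
\begin{enumerate}
\item If $w=0$, then $\Lambda=1+O(\theta^L)$ on $\mathbb A$, and the eigenvalue of $H_L$ is $O(\theta^L)$.
\item If $w>0$, then the eigenvalue of $H_L$ is at least $c_0w$. For $x<|\zeta|<1$ we have $|\Lambda(\zeta)|\le\exp(-c_\zeta w)$, with $c_\zeta>0$ independent of $L$.
\end{enumerate}
\end{theo}
\noindent
Thus $\kappa$ is the partition function per site for the weights $a,b,c,d$, and the XYZ chain has a gap above two ground states. We prove this in Section 3.

\begin{theo}[Trace formula]\label{T:2}
The limit (\ref{E:corr}) exists and does not depend on $\zeta$. It is the average of a translation invariant pure state $\omega$ of $\A$ and its flip. There exist a graded Hilbert space $\HH=\bigoplus_{n\ge0}\HH_n$, with grading operator $D$, and bounded operators $\Phi_\pm(\zeta)$, weakly continuous on $\mathbb A$ and holomorphic inside, such that for arguments of modulus one
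\begin{gather}
\xi^{-D}\Phi_\alpha(\zeta)\xi^D=\Phi_\alpha(\xi\zeta),\qquad
\Phi_\alpha(-\zeta)=\alpha\Phi_\alpha(\zeta),\qquad
\Phi_\alpha(x\zeta)=\Phi_\alpha(\zeta)^*,\label{E:hom}\\
\sum_\alpha\Phi_\alpha(\zeta)^*\Phi_\alpha(\zeta)=1,\qquad
\Phi_\alpha(\zeta)\Phi_\beta(\zeta)^*=\delta_{\alpha\beta},\label{E:unit}\\
\Phi_\gamma(\zeta_2)\Phi_\alpha(\zeta_1)=\sum_{\beta,\delta}R(\zeta_1/\zeta_2)_{\alpha\gamma,\beta\delta}\,\Phi_\beta(\zeta_1)\Phi_\delta(\zeta_2).\label{E:comm}
\end{gather}
The algebra $\A_+$ acts irreducibly on $\HH$ by
\begin{equation}\label{E:rep}
E_{\alpha_1\beta_1}\otimes\cdots\otimes E_{\alpha_n\beta_n}\mapsto
\Phi_{\alpha_1}(1)^*\cdots\Phi_{\alpha_n}(1)^*\,\Phi_{\beta_n}(1)\cdots\Phi_{\beta_1}(1),
\end{equation}
and $\omega(A)=\Tr(x^{2D}A)/\Tr(x^{2D})$ for all $A\in\A_+$.
\end{theo}
\noindent
The proof occupies Sections 4 and 5.

\begin{theo}[Spectrum of the corner transfer matrix]\label{T:3}
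$$\Tr_{\HH}(z^D)=\prod_{n\ge1}(1+z^n).$$
\end{theo}
\noindent
The proof is given in Section 6. Now define functions with values in $V^{\otimes n}$ by
$$G_n(\zeta_1,\ldots,\zeta_n)_{\alpha_1\ldots\alpha_n}=\Tr\big(x^{2D}\Phi_{\alpha_1}(\zeta_1)\cdots\Phi_{\alpha_n}(\zeta_n)\big)/\Tr(x^{2D}).$$
By Theorem~\ref{T:2}, the $n$-site correlation functions are the components of $G_{2n}(x,\ldots,x,1,\ldots,1)$.

\begin{theo}[Elliptic qKZ equations]\label{T:4}
The function $G_n$ extends meromorphically to $(\C^*)^n$, and
\begin{align}
G_n(\ldots,\zeta_{j+1},\zeta_j,\ldots)&=(PR)^{j,j+1}(\zeta_j/\zeta_{j+1})\,G_n(\ldots,\zeta_j,\zeta_{j+1},\ldots),\label{E:q1}\\
G_n(\zeta_1,\ldots,\zeta_n)_{\alpha_1\ldots\alpha_n}&=G_n(x^2\zeta_n,\zeta_1,\ldots,\zeta_{n-1})_{\alpha_n\alpha_1\ldots\alpha_{n-1}},\label{E:q2}\\
\sum_\alpha G_n(\ldots,x\zeta,\zeta,\ldots)_{\ldots\alpha\alpha\ldots}&=G_{n-2}(\ldots).\label{E:q3}
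\end{align}
\end{theo}
\noindent
These are the equations of \cite{JMN}; we derive them in Section 7.

\begin{theo}[Baxter-Kelland and Barber-Baxter formulas]\label{T:5}
Set
$$P_0=\prod_{n\ge1}\left(\frac{1+p^n}{1-p^n}\cdot\frac{1-x^{2n}}{1+x^{2n}}\right)^2,\qquad
M_0=\prod_{n\ge1}\frac{1-x^{4n-2}}{1+x^{4n-2}}.$$
Then $\omega(\sigma^z_1)=P_0$, and
$$\lim_{n\to\infty}\langle\sigma^z_1\sigma^z_n\rangle=P_0^2,\qquad
\lim_{n\to\infty}\langle\sigma^z_1\sigma^z_2\cdots\sigma^z_n\rangle=M_0^2.$$
\end{theo}
\noindent
The product $\sigma^z_1\cdots\sigma^z_n$ equals the product of two face spins at distance $n$, so $M_0$ is the spontaneous magnetization. We compute $P_0$ in Section 5 and $M_0$ in Section 6.

\paragraph{Remark 1.} By Theorem~\ref{T:2}, the operator $x^{2D}/\Tr(x^{2D})$ is the reduced density matrix of half of the XYZ chain. Hence Theorem~\ref{T:3} gives the full entanglement spectrum.

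\paragraph{Remark 2.} The product in Theorem~\ref{T:3} is the principal character of a level one $\widehat{\mathfrak{sl}}_2$-module. We do not identify $\Phi_\pm$ with the twisted intertwiners of \cite{JKOS}, and we do not treat Belavin's R-matrices of higher rank.

\section{The spectrum of the transfer matrix}

Let $M_n(\zeta)=R^{\circ1}(\zeta)\cdots R^{\circ n}(\zeta)$, viewed as a $2\times2$ matrix with entries in $\A_+$. By (\ref{E:R}),
\begin{equation}\label{E:cross}
M_n(x\zeta)_{\alpha\beta}=(M_n(\zeta)^{-1})_{\beta\alpha},
\end{equation}
and for $|\zeta|=1$ this equals $(M_n(\zeta)_{\alpha\beta})^*$. So the entries of $M_n$ have norm at most $1$ on both boundary circles of $\mathbb A$. By the maximum principle,
\begin{equation}\label{E:bound}
\|M_n(\zeta)_{\alpha\beta}\|\le1\qquad(\zeta\in\mathbb A).
\end{equation}

Define $\K_n(\zeta)\in\mathrm{End}(V\otimes V)\otimes\A_+$ by
$$(\K_n)_{\alpha\gamma,\beta\delta}=(M_n^{-1}E_{\alpha\gamma}M_n)_{\beta\delta}=(M_n^{-1})_{\beta\alpha}(M_n)_{\gamma\delta}.$$
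It is the product over the sites $1,\ldots,n$ of copies of
$$K(\zeta)=(R^{13}(\zeta)^{-1})^{t_1}R^{23}(\zeta)=g(\zeta)^{-1}R_0^{13}(x\zeta)R_0^{23}(\zeta),$$
where the third factor is the site. We have $e^*K=e^*$, so the subspace $e^\perp\subset V\otimes V$ is invariant. The restriction of $\K_n$ to $e^\perp$ vanishes exactly when all $M_n^{-1}E_{\alpha\gamma}M_n$ act trivially on $V_\circ$. In particular $K(1)|_{e^\perp}=0$.

Fix $\rho<1$ such that $\rho>y^{1/2}$ for $s=1$, and hence for all $s$.

\begin{lem}\label{L:mem}
There exist $C$ and $\theta<1$, independent of $s\in[0,1]$, such that
$$\|\K_n(\zeta)|_{e^\perp}\|\le C\theta^n\qquad(\rho\le|\zeta|\le\rho^{-1}).$$
For small $s$ the same holds with $\rho$ replaced by $1/2$.
\end{lem}
\noindent
\textit{Proof.} At $s=0$, the matrix $PR$ is diagonal. Conjugation by $R^{\circ1}$ then turns any operator on $V_\circ$ into one which is diagonal in $V_\circ$, and moves a diagonal operator entirely to site $1$. Hence $\K_2|_{e^\perp}=0$. By continuity, the lemma holds for small $s$ on any fixed annulus. From now on let $s$ be bounded away from $0$.

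The function $K$ is holomorphic for $y<|\zeta|<y^{-1}$. We first bound $\K_n|_{e^\perp}$ on the circles $|\zeta|=y^{\pm1/2}$. Put
$$Q=PR_0(x^{-1}),\qquad \tilde K(\zeta)=g(\zeta)^{-1}R_0^{13}(\zeta)R_0^{23}(x\zeta).$$
The Yang-Baxter equation gives $KQ=Q\tilde K$. The relation $R_0(\zeta)R_0(\zeta^{-1})=g$ gives $\tilde K(\zeta)^{-1}=K(x^{-1}\zeta^{-1})^t$, where $t$ is the full transposition. Thus
\begin{equation}\label{E:KQK}
K(\zeta)\,Q\,K(x^{-1}\zeta^{-1})^t=Q.
\end{equation}
The operator $Q$ kills $e$. It has eigenvalue $2$ on $v_+\otimes v_+-v_-\otimes v_-$. By the duplication formula for $\snh$, its eigenvalues on $v_+\otimes v_-\pm v_-\otimes v_+$ are
$$\frac{2\sqrt{(1+\snh^2\lambda)(1+k^2\snh^2\lambda)}}{1\pm k\snh^2\lambda}.$$
Note that $1-k\snh^2\lambda$ has the sign of $I'/2-\lambda$, and that $K(\zeta)^*=K(\bar\zeta)^t$.

If $\lambda<I'/2$, then $y=x$ and $Q$ is positive on $e^\perp$. On the circle $|\zeta|=y^{-1/2}$, equation (\ref{E:KQK}) reads $KQK^*=Q$.

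If $\lambda>I'/2$, then $y=p^{1/2}/x$ and $|Q|=QY$, where $Y=\sigma^y\otimes\sigma^y$. On the circle $|\zeta|=y^{1/2}$ we have $\bar\zeta=p^{1/2}x^{-1}\zeta^{-1}$. Since $K(p^{1/2}\zeta)=YK(\zeta)Y$, we get $K|Q|K^*=|Q|$ there.

In both cases $|Q|^{-1/2}K|Q|^{1/2}$ is unitary on $e^\perp\otimes V$ along one of the two circles. So $\K_n|_{e^\perp}$ is bounded there uniformly in $n$.

If $\lambda=I'/2$, compare with the parameter $\lambda-\delta$. This changes $K$ on the corresponding circle by $O(\delta)$, and the new $Q$ has condition number $O(\delta^{-1})$ on $e^\perp$. We obtain the bound $C_\delta(1+C\delta^{1/2})^n$ for every small $\delta>0$.

The bound carries over to the other circle. Indeed $M_n(\zeta)^*=M_n(1/\bar\zeta)^{-1}$, so
$$(\K_n(\zeta)_{\alpha\gamma,\beta\delta})^*=\K_n(1/\bar\zeta)_{\gamma\alpha,\delta\beta},$$
and $P$ preserves $e^\perp$.

Finally, $\K_n|_{e^\perp}$ vanishes to order $n$ at $\zeta=1$. Let $\mathsf G>0$ be the Green function of the annulus $y^{1/2}<|\zeta|<y^{-1/2}$. By the maximum principle, the boundary estimate improves inside by the factor $\exp(-n\mathsf G(\zeta,1))$. This proves the lemma, provided $\delta$ is taken small enough in the last case.\qed

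\begin{cor}\label{C:mem}
For $\rho\le|\zeta|\le\rho^{-1}$, the following hold uniformly in $\zeta$ and $s$.
\begin{enumerate}
\item[i)] $T_L(x\zeta)T_L(\zeta)=1+O(\theta^L)$ in operator norm (for $s>0$).
\item[ii)] $M_n^{-1}E_{\alpha\gamma}M_n$ converges in norm to an element of $1\otimes\A_+$.
\item[iii)] The product of an entry of $M_n$ and an entry of $M_n^{-1}$, in either order, is bounded independently of $n$.
\end{enumerate}
\end{cor}
\noindent
\textit{Proof.} By (\ref{E:cross}), the product in i) is the trace of $\K_L$ over $V\otimes V$. The quotient by $e^\perp$ contributes $1$, which proves i). Since $Ke-e$ takes values in $e^\perp$, we have $\K_ne-\K_{n-1}e=O(\theta^n)$. So $\K_n$ converges, and its limit kills $e^\perp$. This gives ii) and one order in iii). For the other order, note that $M_n(\zeta)^{-1}$ is $M_n(\zeta^{-1})$ with the sites reversed.\qed

\paragraph{}\textit{Proof of Theorem~\ref{T:1}.} For $|\zeta|=1$ we have $T_L(\zeta)^*=T_L(x\zeta)$, so the transfer matrices have a joint orthonormal eigenbasis. By Corollary~\ref{C:mem}, for large $L$ they are invertible on the unit circle, for all $s$. Consider
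$$\N=\frac1{2\pi i}\oint_{|\zeta|=1}T_L(\zeta)^{-1}T_L'(\zeta)\,d\zeta.$$
Its eigenvalues are the winding numbers $w$ of the functions $\Lambda$. Thus $\N$ is self-adjoint, has integer spectrum, and is continuous in $s$. Its multiplicities therefore do not depend on $s$. At $s=0$ we have $T_L(\zeta)=T_L(1)\zeta^{\N}$, where $\N$ counts the bonds joining unequal spins. This gives the multiplicities $2\binom Lw$. Continuity also shows that the shift, which has finite order, acts trivially on $\ker\N$.

Let $s>0$. Write $\log(\Lambda(\zeta)\Lambda(x\zeta))=\sum_n\varepsilon_n\zeta^n$, so that $|\varepsilon_n|\le C\theta^L\rho^{|n|}$. Set
$$\eta(\zeta)=\sum_n\frac{\varepsilon_n\zeta^n}{1+x^n},\qquad B=\Lambda\exp(-\eta).$$
Then $\eta=O(\theta^L)$ on $\mathbb A$ and $\eta'(1)=O(\theta^L)$. On the unit circle we have $B(\zeta)B(x\zeta)=1$ and $B(x\zeta)=\overline{B(\zeta)}$. So $B$ has modulus one on both boundary circles, with winding numbers $w$ and $-w$. It has $2w$ zeros in $\mathbb A$, all in the region $x/\rho\le|\zeta|\le\rho$.

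If $w=0$, then $B$ is a constant $\pm1$, and $\Lambda(1)=1$ forces $B=1$. This proves the first statement.

In general, $-\log|B|$ is the sum of the Green functions of $\mathbb A$ with poles at the zeros. This gives the bound on $|\Lambda(\zeta)|$. The same function is nonnegative and harmonic for $\rho<|\zeta|<1$, with mean $w\log(1/r)$ on the circle of radius $r$. Apply Harnack's inequality on the circle $r=\rho^{1/2}$, and then the maximum principle. We get
$$-\log|B(\zeta)|\ge2c_0w\log(1/|\zeta|)\qquad(\rho^{1/2}\le|\zeta|\le1),$$
where $c_0>0$ depends only on $\rho$. Hence the eigenvalue $B'(1)/B(1)+\eta'(1)$ of $H_L$ is at least $2c_0w-O(\theta^L)$.\qed

Note that the gap just obtained is uniform in $s\in[0,1]$.

\section{Half-infinite transfer matrices}

We may now apply Theorem~\ref{T:flow} to $H_L$, after removing the additive constant coming from $\kappa$. The vectors $\Psi_L^\pm=U_L(s)v_\pm^{\otimes L}$ form an orthonormal basis of $\ker\N$, and the flip exchanges them. Let $\omega_0$ be the state with all spins equal to $+$, and set $\omega=\omega_0\circ\Gamma_s$. This state is pure and is invariant under translations and $\Theta$. For local $A$ and $\zeta\in\mathbb A$,
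\begin{equation}\label{E:Psi}
\langle\Psi_L^+,A\Psi_L^+\rangle\to\omega(A),\quad
\langle\Psi_L^-,A\Psi_L^+\rangle\to0,\quad
T_L(\zeta)\Psi_L^+=\Psi_L^++O(\theta^L).
\end{equation}
For $x<\zeta<1$ the two leading eigenvalues of $T_L(\zeta)$ have eigenvectors $\Psi_L^+\pm\Psi_L^-$. They are real, because each is the only eigenvalue close to $1$ in its eigenspace of the flip. The claims of Theorem~\ref{T:2} about the limit (\ref{E:corr}) follow.

By Theorem~\ref{T:flow}, the representation of $\A$ defined by $\omega$ is a tensor product of irreducible representations of $\A_-$ and $\A_+$. Let $\HH$ be the second factor. By $\Theta$-invariance the first factor is its conjugate. So we may realize the tensor product as the space $\mathcal S$ of Hilbert-Schmidt operators on $\HH$. Here $A\in\A_+$ acts by $X\mapsto AX$, and $A\in\A_-$ acts by $X\mapsto X\Theta(A)^*$.

The map $X\mapsto X^*$ implements $\Theta$. We may therefore represent $\omega$ by a unit vector $\Omega=\Omega^*\in\mathcal S$. \textit{The singular values of $\Omega$ are continuous in $s\in[0,1]$}, since they are the Schmidt coefficients of the image of a product vector under $u_s^*$. We set $\omega(X)=\Tr(\Omega^2X)$ for every bounded operator $X$ on $\HH$.

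For $|\zeta|=1$, define
$$\tau_\zeta:\mathrm{End}(V_\circ)\otimes\A_+\to\A_+,\qquad\tau_\zeta(A)=\lim_{n\to\infty}M_n(\zeta)^*AM_n(\zeta).$$
For local $A$, the limit exists by Corollary~\ref{C:mem} ii), applied to the sites beyond the support of $A$. It is norm continuous in $(s,\zeta)$. If $A\in\A_+$ is supported on the first $m$ sites, then $A=\tau_\zeta(M_mAM_m^*)$. So $\tau_\zeta$ is an isomorphism. Note that $\tau_1$ moves $V_\circ$ to site $1$ and shifts the other sites.

\begin{prop}\label{P:Phi}
For $|\zeta|=1$ there exists a unitary operator $\Phi(\zeta)=\sum_\alpha v_\alpha\otimes\Phi_\alpha(\zeta)$ from $\HH$ to $V_\circ\otimes\HH$, unique up to a phase, such that $\Phi(\zeta)^*A\Phi(\zeta)=\tau_\zeta(A)$. There is a phase $\psi(\zeta)$ with
\begin{equation}\label{E:PhiOm}
\Phi_\alpha(\zeta)\Omega=\psi(\zeta)\,\Omega\,\Phi_\alpha(\zeta)^*.
\end{equation}
\end{prop}
\noindent
\textit{Proof.} Write $T_L=\Tr_{V_\circ}(M_-M_+)$, where $M_\pm$ are the products over the two halves of the ring. Then $M_-^*=\Theta(M_+)$, if $\Theta$ acts on $\mathrm{End}(V_\circ)$ by complex conjugation. For a local element $A$ of $\A_-\otimes\mathrm{End}(V_\circ)\otimes\A_+$, put
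$$A'=\lim M_-AM_-^*=(\Theta\tau_\zeta\Theta\otimes1)(A),\qquad A''=\lim M_+^*AM_+=(1\otimes\tau_\zeta)(A).$$
Neither limit acts on $V_\circ$. Computing $\Tr_{V_\circ}(M_-AM_+)$ in two ways gives
\begin{equation}\label{E:AT}
\|A'T_L(\zeta)-T_L(\zeta)A''\|\to0.
\end{equation}
By (\ref{E:Psi}) and $T_L(\zeta)^*=T_L(x\zeta)$, it follows that $\omega(A')=\omega(A'')$.

So the two irreducible representations $A\mapsto A'$ and $A\mapsto A''$ on $\mathcal S$ are equivalent. In the first one, $\A_+$ acts as a multiple of $\HH$. On the other hand, the representation $\tau_\zeta$ on $\HH$ has the form $V_\circ\otimes\HH'$ with $\HH'$ irreducible. Hence $\HH'\simeq\HH$, which gives $\Phi(\zeta)$.

In the irreducible representation $V_\circ\otimes\mathcal S$, the state $A\mapsto\omega(A'')$ is given by the vector $\sum v_\alpha\otimes\Phi_\alpha\Omega$. Applying $\Theta$, we see that $A\mapsto\omega(A')$ is given by $\sum v_\alpha\otimes\Omega\Phi_\alpha^*$. These vectors must be proportional.\qed

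This proves (\ref{E:unit}) and (\ref{E:rep}). We choose the phase of $\Phi(1)$ so that $\psi(1)=1$. For a bounded operator $X$ on $\HH$, set
$$X^{(1)}=\sum_\alpha\Phi_\alpha(1)^*X\Phi_\alpha(1),\qquad X^{(n)}=(X^{(n-1)})^{(1)}.$$
This endomorphism extends the shift and preserves $\omega$. The operator $X^{(n)}$ commutes with the first $n$ sites, so all weak limit points of $X^{(n)}$ are scalars. Therefore
\begin{equation}\label{E:weak}
X^{(n)}\to\omega(X)\quad\text{weakly}.
\end{equation}

\begin{lem}\label{L:lip}
For local $A$, the vector $M_n(\zeta)_{\alpha\beta}A\Omega$ is a Lipschitz function on the unit circle, uniformly in $n$.
\end{lem}
\noindent
\textit{Proof.} Splitting off the sites up to the support of $A$ and using translation invariance, we may assume $A=1$. By Cauchy's estimate, it suffices to bound the vector for $\rho\le|\zeta|\le\rho^{-1}$. For $|\zeta|\le1$ this is (\ref{E:bound}).

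Let $1\le|\zeta|\le\rho^{-1}$, so that $x\zeta\in\mathbb A$. Write $T_L=\Tr_{V_\circ}(M_nM')$, where $M'$ is the product over the remaining sites. Then
$$M_n(\zeta)_{\alpha\beta}T_L(x\zeta)=\sum_{\gamma,\delta}\big(M_n(\zeta)_{\alpha\beta}M_n(x\zeta)_{\gamma\delta}\big)M'(x\zeta)_{\delta\gamma}.$$
This is bounded independently of $n$ and $L$, by Corollary~\ref{C:mem} iii) and (\ref{E:bound}). Apply it to $\Psi_L^+$, let $L\to\infty$, and use (\ref{E:Psi}).\qed

\begin{lem}\label{L:stair}
For $|\zeta|=1$ and all $n$,
\begin{equation}\label{E:stair}
\Phi_\alpha(\zeta)=\sum_\beta M_n(\zeta)_{\alpha\beta}\Phi_\beta(\zeta)^{(n)},\qquad
M_n(\zeta)_{\alpha\beta}=\Phi_\alpha(\zeta)\big(\Phi_\beta(\zeta)^*\big)^{(n)}.
\end{equation}
\end{lem}
\noindent
\textit{Proof.} The two identities are equivalent by (\ref{E:unit}). For $n=1$, both sides of the first one implement $\tau_\zeta$, so they differ by a phase. Iterating, we get
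$$M_n(\zeta)_{\alpha\beta}=t(\zeta)^n\,\Phi_\alpha(\zeta)\big(\Phi_\beta(\zeta)^*\big)^{(n)},\qquad|t(\zeta)|=1.$$
Substituting $R(1)=P$ shows that $t(1)=1$. Now fix $\xi$ on the circle and consider
$$F_n(\zeta)=\sum_{\alpha,\beta}\omega\big(\Phi_\alpha(\xi)^*\,\Phi_\beta(\xi)^{(n)}M_n(\zeta)_{\alpha\beta}\big).$$
By Lemma~\ref{L:lip}, it is Lipschitz in $\zeta$, uniformly in $n$ and $\xi$. The last two factors commute. Hence, with $X=\sum_\alpha\Phi_\alpha(\xi)^*\Phi_\alpha(\zeta)$,
$$F_n(\zeta)=t(\zeta)^n\,\omega\big(X(X^*)^{(n)}\big)=t(\zeta)^n\big(|\omega(X)|^2+o(1)\big),$$
while $F_n(\xi)=t(\xi)^n$. If $\zeta$ is close to $\xi$, it follows that $(t(\zeta)/t(\xi))^n$ is close to $1$ for all large $n$. So $t$ is locally constant, and $t=1$.\qed

Multiplying the first identity for $n=1$ on the left by $\Phi_\gamma(1)$, we obtain (\ref{E:comm}) in the case $\zeta_2=1$. Let $S=(b+c)/\kappa$ be the eigenvalue of $R$ on $e$. Summing over $\alpha=\gamma$ gives
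\begin{equation}\label{E:S}
\sum_\alpha\Phi_\alpha(1)\Phi_\alpha(\zeta)=S(\zeta)\sum_\alpha\Phi_\alpha(\zeta)\Phi_\alpha(1).
\end{equation}

\section{The trace formula and the Baxter-Kelland formula}

We now continue $\Phi$ into the annulus. Introduce the half-row with parameter $\zeta$ on the first $n$ sites and parameter $1$ afterwards:
$$W_{n,\alpha}(\zeta)=\sum_\beta M_n(\zeta)_{\alpha\beta}\Phi_\beta(1)^{(n)}.$$
It is holomorphic and uniformly bounded on $\mathbb A$, and its two factors commute. For $|\zeta|=1$, set
$$\chi(\zeta)=\sum_\beta\omega\big(\Phi_\beta(\zeta)^*\Phi_\beta(1)\big),\qquad
\tilde\chi(\zeta)=\sum_\beta\omega\big(\Phi_\beta(1)\Phi_\beta(\zeta)\big).$$
By (\ref{E:stair}), (\ref{E:cross}) and (\ref{E:weak}), we have the weak limits
\begin{equation}\label{E:W}
W_{n,\alpha}(\zeta)\to\chi(\zeta)\Phi_\alpha(\zeta),\qquad
W_{n,\alpha}(x\zeta)\to\tilde\chi(\zeta)\Phi_\alpha(\zeta)^*.
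\end{equation}
Apply Lemma~\ref{L:lip} to $W_{n,\alpha}(\zeta)$ and to $W_{n,\alpha}(x\zeta)^*$. It shows that matrix elements are equicontinuous on both circles. They thus converge uniformly there, and hence on $\mathbb A$. The limit $W_\alpha(\zeta)$ is weakly continuous on $\mathbb A$ and holomorphic inside. Define
$$f(\zeta)=\sum_\alpha\omega\big(\Phi_\alpha(1)^*W_\alpha(\zeta)\big).$$

The function $S$ has modulus one on the unit circle. Its winding number is zero, since $S=1$ at $s=0$. So
$$\log S(\zeta)=\sum_{n\ge1}S_n(\zeta^{-n}-\zeta^n),$$
where the coefficients $S_n$ are real and decay exponentially.

\begin{prop}\label{P:f}
On $\mathbb A$ we have
$$f(\zeta)=\exp\Big(2\sum_{n\ge1}S_n\frac{\zeta^n+\zeta^{-n}-2}{x^{-n}-x^n}\Big).$$
\end{prop}
\noindent
\textit{Proof.} For $|\zeta|=1$, equations (\ref{E:W}) and (\ref{E:S}) give
\begin{equation}\label{E:fb}
f(\zeta)=|\chi(\zeta)|^2,\qquad
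f(x\zeta)=\tilde\chi(\zeta)\,\overline{\sum_\alpha\omega\big(\Phi_\alpha(\zeta)\Phi_\alpha(1)\big)}=S(\zeta)|\tilde\chi(\zeta)|^2.
\end{equation}
The exponential in the statement is positive on the unit circle, and its argument at $x\zeta$ is that of $S(\zeta)$. The quotient of $f$ by it is therefore holomorphic and real on both circles. So it is constant, and $f(1)=1$.\qed

\paragraph{}\textit{Computation of $P_0$.} By (\ref{E:R}), $M_n(-1)=\sigma^z_\circ M_n(1)\sigma^z_\circ$. So $\Phi_\alpha(-1)$ equals $\alpha\Phi_\alpha(1)$ up to a phase independent of $\alpha$. Hence
$$|\omega(\sigma^z_1)|=|\chi(-1)|=\exp\Big(-4\sum_{n\ \mathrm{odd}}\frac{S_n}{x^{-n}-x^n}\Big).$$
The odd coefficients are determined by $S(\zeta)/S(-\zeta)=(1+b)/(1-b)$. Modulo $\zeta\mapsto p\zeta$, this elliptic function has simple zeros at $x^{-1},-x$ and simple poles at $x,-x^{-1}$. It equals $1$ at $\zeta=1$. Thus
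$$\frac{S(\zeta)}{S(-\zeta)}=\frac{\vartheta(x\zeta)\vartheta(-x/\zeta)}{\vartheta(x/\zeta)\vartheta(-x\zeta)},\qquad
\vartheta(z)=\prod_{m\ge0}(1-p^mz)(1-p^{m+1}/z),$$
also for $p=0$ by continuity. Expanding the logarithm, we find for odd $n$
$$S_n=\frac{x^n-p^nx^{-n}}{n(1-p^n)},\qquad
\frac{S_n}{x^{-n}-x^n}=\frac1n\Big(\frac{x^{2n}}{1-x^{2n}}-\frac{p^n}{1-p^n}\Big).$$
Since
$$\log\prod_{m\ge1}\frac{1-z^m}{1+z^m}=-2\sum_{n\ \mathrm{odd}}\frac{z^n}{n(1-z^n)},$$
we get $|\omega(\sigma_1^z)|=P_0$. The sign is positive by continuity in $s$. By (\ref{E:weak}), $\langle\sigma^z_1\sigma^z_n\rangle\to P_0^2$.\qed

\paragraph{}\textit{End of the proof of Theorem~\ref{T:2}.} By Proposition~\ref{P:f}, $\chi$ has no zeros. We fix the phase of $\Phi(\zeta)$ by requiring $\chi(\zeta)>0$. Then $\Phi_\alpha(-1)=\alpha\Phi_\alpha(1)$. Also $\Phi_\alpha=f^{-1/2}W_\alpha$ on the unit circle, and this formula extends $\Phi_\alpha$ to $\mathbb A$.

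Next we determine $\psi$. By (\ref{E:PhiOm}),
$$\chi(\zeta)=\sum_\beta\langle\Phi_\beta(\zeta)\Omega,\Phi_\beta(1)\Omega\rangle
=\overline{\psi(\zeta)}\sum_\beta\langle\Omega\Phi_\beta(\zeta)^*,\Omega\Phi_\beta(1)^*\rangle
=\overline{\psi(\zeta)}\,\overline{\chi(\zeta)}.$$
So $\psi=1$. Using (\ref{E:PhiOm}) twice, we now get
$$\sum_\alpha\omega\big(\Phi_\alpha(\zeta)\Phi_\alpha(1)\big)=\overline{\tilde\chi(\zeta)}.$$
Thus (\ref{E:fb}) becomes $f(x\zeta)=\tilde\chi(\zeta)^2$. By (\ref{E:W}),
$$\Phi_\alpha(x\zeta)=\epsilon\,\Phi_\alpha(\zeta)^*,\qquad\epsilon=\pm1,$$
and $\epsilon$ is constant by continuity. Hence $\Phi_\alpha(\zeta)\Omega=\epsilon\,\Omega\,\Phi_\alpha(x\zeta)$. For the Laurent coefficients of $\Phi_\alpha(\zeta)=\sum_m\Phi_{\alpha,m}\zeta^m$, this means
\begin{equation}\label{E:modes}
\Phi_{\alpha,m}\Omega=\epsilon x^m\,\Omega\,\Phi_{\alpha,m}.
\end{equation}

So $\Phi_{\alpha,m}$ multiplies the eigenvalues of $\Omega$ by $\epsilon x^{-m}$. It follows that $\mathrm{sgn}(\Omega)$ commutes with all the operators (\ref{E:rep}). By irreducibility it is a nonzero scalar. Thus $\epsilon=1$, and we may assume $\Omega>0$. Similarly, the sum of the eigenspaces with eigenvalues in $\|\Omega\|x^{\Z}$ is invariant under $\A_+$, so it equals $\HH$.

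We conclude that $\Omega=\|\Omega\|x^D$, where $D$ has nonnegative integer eigenvalues of finite multiplicity. By (\ref{E:modes}), $\Phi_{\alpha,m}$ lowers $D$ by $m$. This proves (\ref{E:hom}) and the formula for $\omega$. Conjugating the case $\zeta_2=1$ of (\ref{E:comm}) by $\xi^D$ gives the general case.\qed

\section{The character and the Barber-Baxter formula}

Let $m_n=\dim\HH_n$, and let $p_n$ be the number of partitions of $n$ into distinct parts. The singular values of $\Omega$ are continuous in $s$, and their ratios are integer powers of $x$. So $m_n$ does not depend on $s\in(0,1]$. At $s=0$ the operator $\Omega$ has rank one, whence $m_0=1$.

We identify the graded spaces $\HH$ for all $s>0$, and let $v_0\in\HH_0$ be a unit vector. As $s\to0$, $\Omega$ tends in $\mathcal S$ to the projector onto $v_0$. We will bound $m_n$ from both sides in this limit.

For a word $\pi=(\alpha_1,\alpha_2,\ldots)$, a \textit{wall} is an index $j$ with $\alpha_j\ne\alpha_{j+1}$. Let $|\pi|$ be the sum of the walls. There are exactly $p_n$ infinite words which end in $+$ and satisfy $|\pi|=n$.

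\begin{lem}\label{L:low}
We have $m_n\ge p_n$.
\end{lem}
\noindent
\textit{Proof.} Let $A$ be supported on the first $l$ sites. By (\ref{E:hom}), $\zeta^{-D}A\zeta^D$ is given by (\ref{E:rep}) with $\Phi(\zeta)$ in place of $\Phi(1)$. It is thus obtained by applying $\tau_\zeta$ successively $l$ times. So it is an element of $\A_+$ which is norm continuous in $s\in[0,1]$ and $|\zeta|=1$.

At $s=0$, the isomorphism $\tau_\zeta$ is implemented on the space with basis the infinite words ending in $+$. The implementing operator removes the first letter and multiplies by $\zeta$ to the number of walls. Hence at $s=0$ the role of $D$ is played by $|\pi|$.

For $|\pi|=n$, let $A_\pi$ be the matrix unit on the first $n+1$ sites which turns $(+,\ldots,+)$ into the beginning of $\pi$. Then $\|\zeta^{-D}A_\pi\zeta^D-\zeta^{-n}A_\pi\|\to0$ as $s\to0$, uniformly in $\zeta$. Averaging over $\zeta$ shows that the distance from $A_\pi v_0$ to $\HH_n$ tends to zero. These $p_n$ vectors are asymptotically orthonormal, because $\omega\to\omega_0$.\qed

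For the opposite bound we use the gap once more. For $|\zeta|=1$, define an operator on $\mathcal S$ by
$$\mathcal T(\zeta)X=\sum_\alpha\Phi_\alpha(\zeta)X\Phi_\alpha(\zeta),$$
and let $\mathcal T_0$ be its average over the circle.

\begin{lem}\label{L:T0}
For small $s$ and $X\perp\Omega$, we have $|\langle X,\mathcal T_0X\rangle|\le\sqrt{4/7}\,\|X\|^2$.
\end{lem}
\noindent
\textit{Proof.} By the proof of Proposition~\ref{P:Phi}, $\mathcal T(\zeta)$ is unitary, fixes $\Omega$, and satisfies $\mathcal TA''=A'\mathcal T$. Comparing with (\ref{E:AT}), we get for local $A\in\A$
$$\langle A\Omega,\mathcal T(\zeta)A\Omega\rangle=\lim_{L\to\infty}\langle A\Psi_L^+,T_L(\zeta)A\Psi_L^+\rangle.$$
If $\omega(A)=0$, then $A\Psi_L^+$ is asymptotically orthogonal to $\ker\N$ by (\ref{E:Psi}). So it suffices to bound the constant term of the function $B=\sum B_m\zeta^m$ of Section 3, for $w>0$.

We have $\sum|B_m|^2=\sum|B_m|^2x^{2m}=1$. By the last assertion of Lemma~\ref{L:mem}, $B$ has a zero with $2x\le|\zeta|\le1/2$. Evaluate $B$ there and apply the Cauchy-Schwarz inequality separately to the terms with $m>0$ and $m<0$. This gives $|B_0|\le2\big((1-|B_0|^2)/3\big)^{1/2}$, that is, $|B_0|^2\le4/7$.\qed

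\begin{lem}\label{L:up}
We have $m_0+\cdots+m_n\le p_0+\cdots+p_n$.
\end{lem}
\noindent
\textit{Proof.} By (\ref{E:hom}), $\|\Phi_{\alpha,-m}\|\le x^m$ for $m>0$, and $\Phi_{\alpha,0}$ is self-adjoint. So along a sequence $s\to0$ the operators $\Phi_\alpha(\zeta)$ converge strongly to operators $\phi_\alpha(\zeta)$ which preserve each $\HH_{\le n}$ and are polynomial in $\zeta$ there. The constant term $\phi_\alpha(0)$ preserves the degree and is self-adjoint. In the limit we have $\sum_\alpha\|\phi_\alpha(1)v\|^2=\|v\|^2$ and
$$\phi_\gamma(\zeta_2)\phi_\alpha(\zeta_1)=(\zeta_1/\zeta_2)^{1-\delta_{\alpha\gamma}}\phi_\gamma(\zeta_1)\phi_\alpha(\zeta_2).$$

Let $\pi=(\alpha_1,\ldots,\alpha_l)$, and let $w_j$ be the number of walls of $\pi$ which are at least $j$. For $v\in\HH_{\le n}$, the vector $\phi_{\alpha_l}(\zeta_l)\cdots\phi_{\alpha_1}(\zeta_1)v$ is a polynomial of total degree at most $n$. By the last relation, its quotient by $\prod\zeta_j^{w_j}$ is symmetric. The quotient is polynomial in $\zeta_l$, since $w_l=0$, and hence in all the variables. As $\sum w_j=|\pi|$, we conclude that
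\begin{equation}\label{E:van}
\phi_\pi v:=\phi_{\alpha_l}(1)\cdots\phi_{\alpha_1}(1)v=0\qquad\text{if }|\pi|>n.
\end{equation}
The same divisibility for $l=2$ shows that $\phi_\pm(0)\phi_\mp(0)=0$.

Let $v\in\HH_j$, $j\ge1$, be a unit eigenvector of $\phi_\alpha(0)$ with eigenvalue $t\ne0$. Then $\phi_{-\alpha}(0)v=0$. The projector $X$ onto $v$ satisfies $\langle\Omega,X\rangle\to0$ and $\langle X,\mathcal T_0X\rangle\to t^2$. So $|t|<1$ by Lemma~\ref{L:T0}. Also $\phi_-(1)v_0=0$, because $\omega(E_{--})\to0$. Therefore, as $m\to\infty$, $\phi_-(1)^m$ tends to zero on $\HH_{\le n}$, and $\phi_+(1)^m$ tends to zero on a subspace $\mathcal Z\subset\HH_{\le n}$ of codimension at most one.

By (\ref{E:van}), for $v\in\HH_{\le n}$ and every $m$,
$$\|v\|^2=\sum_\pi\|\phi_{\alpha_{n+1}}(1)^m\phi_\pi v\|^2,$$
where $\pi$ runs over the words of length $n+1$ with $|\pi|\le n$. Exactly $p_0+\cdots+p_n$ of these words end in $+$. If $\phi_\pi v\in\mathcal Z$ for all of them, then the right side tends to zero, so $v=0$. This gives the required bound on $\dim\HH_{\le n}$.\qed

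Lemmas~\ref{L:low} and~\ref{L:up} prove Theorem~\ref{T:3}.

\paragraph{}\textit{Computation of $M_0$.} Set $X=(-1)^D$. By (\ref{E:hom}), $X\Phi_\alpha(1)=\alpha\Phi_\alpha(1)X$, so $X^{(1)}=\sigma^z_1X$. Hence $\sigma_1^z\cdots\sigma_n^z=X^{(n)}X$, and its value in the state $\omega$ tends to $\omega(X)^2$ by (\ref{E:weak}). By Theorem~\ref{T:3},
$$\omega(X)=\prod_{n\ge1}\frac{1+(-x^2)^n}{1+x^{2n}}=M_0.$$
The flip multiplies $\sigma_1^z\cdots\sigma_n^z$ by $(-1)^n$. So $\omega(\sigma_1^z\cdots\sigma_n^z)\to M_0^2$ along all $n$, whereas \textit{the last limit in Theorem~\ref{T:5} is to be taken along even $n$}, that is, for two faces of the same sublattice. For odd $n$ the average $\langle\sigma_1^z\cdots\sigma_n^z\rangle$ vanishes by symmetry. This completes the proof of Theorem~\ref{T:5}.\qed

\section{The elliptic qKZ equations}

We now prove Theorem~\ref{T:4}. By (\ref{E:hom}), the numerator of $G_n$ equals
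$$\Tr\big((x^2\zeta_n/\zeta_1)^D\,\Phi_{\alpha_1}(1)\,(\zeta_1/\zeta_2)^D\,\Phi_{\alpha_2}(1)\cdots(\zeta_{n-1}/\zeta_n)^D\,\Phi_{\alpha_n}(1)\big).$$
Consider this expression on the alcove
$$|\zeta_1|\le\cdots\le|\zeta_n|\le x^{-2}|\zeta_1|.$$
There, the $n$ numbers raised to the power $D$ have modulus at most $1$ and product $x^2$. So at least one of them has modulus at most $x^{2/n}$. By Theorem~\ref{T:3}, the trace is continuous on the alcove and holomorphic in its interior.

Equation (\ref{E:q2}) is the cyclicity of the trace. Equation (\ref{E:q3}) follows from $\sum_\alpha\Phi_\alpha(1)x^D\Phi_\alpha(1)=x^D$, which is a consequence of (\ref{E:PhiOm}) and (\ref{E:unit}). On the wall $|\zeta_j|=|\zeta_{j+1}|$, equation (\ref{E:q1}) follows from (\ref{E:comm}).

The affine symmetric group acts on $(\C^*)^n$ by permuting the variables and multiplying them by powers of $x^2$. The images of the alcove tile $(\C^*)^n$. The function $\kappa$ extends meromorphically to $\C^*$ by $\kappa(\zeta)\kappa(x\zeta)=g(\zeta)$, and hence so does $R$. By the Yang-Baxter equation and (\ref{E:R}), formulas (\ref{E:q1}) and (\ref{E:q2}) define a meromorphic cocycle for this action. We use it to define $G_n$ on every image of the alcove. The definitions agree on the walls, by (\ref{E:q1}) and (\ref{E:q2}).

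Near any point, multiply by a holomorphic function which clears the poles of the finitely many R-matrices involved. The result is continuous, and it is holomorphic outside finitely many hypersurfaces of the form $|\zeta_i/\zeta_j|=\mathrm{const}$. By Morera's theorem it is holomorphic. So $G_n$ is meromorphic on $(\C^*)^n$, and the three equations hold identically.\qed

\small
\begin{thebibliography}{DKKMT}
\bibitem[ADW]{ADW} M. Aizenman, H. Duminil-Copin, S. Warzel, \textit{Dimerization and N\'eel order in different quantum spin chains through a shared loop representation}, Ann. Henri Poincar\'e \textbf{21} (2020).
\bibitem[BMNS]{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, \textit{Automorphic equivalence within gapped phases of quantum lattice systems}, Comm. Math. Phys. \textbf{309} (2012).
\bibitem[BB]{BB} M. Barber, R. Baxter, \textit{On the spontaneous order of the eight-vertex model}, J. Phys. C \textbf{6} (1973).
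\bibitem[B1]{B1} R. Baxter, \textit{Partition function of the eight-vertex lattice model}, Ann. Phys. \textbf{70} (1972).
\bibitem[B2]{B2} R. Baxter, \textit{Exactly solved models in statistical mechanics}, Academic Press, 1982.
\bibitem[BK]{BK} R. Baxter, S. Kelland, \textit{Spontaneous polarization of the eight-vertex model}, J. Phys. C \textbf{7} (1974).
\bibitem[BJKW]{BJKW} O. Bratteli, P. Jorgensen, A. Kishimoto, R. Werner, \textit{Pure states on $\mathcal O_d$}, J. Operator Theory \textbf{43} (2000).
\bibitem[DKKMT]{DKKMT} H. Duminil-Copin, K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, \textit{On the six-vertex model's free energy}, Comm. Math. Phys. \textbf{395} (2022).
\bibitem[ES]{ES} P. Etingof, O. Schiffmann, \textit{Twisted traces of quantum intertwiners and quantum dynamical R-matrices corresponding to generalized Belavin-Drinfeld triples}, math/0003109.
\bibitem[ESV]{ESV} P. Etingof, O. Schiffmann, A. Varchenko, \textit{Traces of intertwiners for quantum groups and difference equations, II}, math/0207157.
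\bibitem[HW]{HW} M. Hastings, X.-G. Wen, \textit{Quasiadiabatic continuation of quantum states}, Phys. Rev. B \textbf{72} (2005).
\bibitem[IMP]{IMP} E. Ilievski, M. Medenjak, T. Prosen, \textit{Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain}, Phys. Rev. Lett. \textbf{115} (2015).
\bibitem[IKMT]{IKMT} A. Izergin, N. Kitanine, J.-M. Maillet, V. Terras, \textit{Spontaneous magnetization of the XXZ Heisenberg spin-1/2 chain}, Nucl. Phys. B \textbf{554} (1999).
\bibitem[JKOS]{JKOS} M. Jimbo, H. Konno, S. Odake, J. Shiraishi, \textit{Quasi-Hopf twistors for elliptic quantum groups}, Transform. Groups \textbf{4} (1999).
\bibitem[JM]{JM} M. Jimbo, T. Miwa, \textit{Algebraic analysis of solvable lattice models}, AMS, 1995.
\bibitem[JMN]{JMN} M. Jimbo, T. Miwa, A. Nakayashiki, \textit{Difference equations for the correlation functions of the eight-vertex model}, J. Phys. A \textbf{26} (1993).
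\bibitem[JKM]{JKM} J. Johnson, S. Krinsky, B. McCoy, \textit{Vertical-arrow correlation length in the eight-vertex model and the low-lying excitations of the XYZ Hamiltonian}, Phys. Rev. A \textbf{8} (1973).
\bibitem[KZ]{KZ} A. Kl\"umper, J. Zittartz, \textit{Eigenvalues of the eight-vertex model transfer matrix and the spectrum of the XYZ Hamiltonian}, Z. Phys. B \textbf{71} (1988).
\bibitem[K]{K} K. Kozlowski, \textit{On condensation properties of Bethe roots associated with the XXZ chain}, Comm. Math. Phys. \textbf{357} (2018).
\bibitem[KRS]{KRS} P. Kulish, N. Reshetikhin, E. Sklyanin, \textit{Yang-Baxter equation and representation theory I}, Lett. Math. Phys. \textbf{5} (1981).
\bibitem[LP]{LP} M. Lashkevich, Ya. Pugai, \textit{Free field construction for correlation functions of the eight-vertex model}, Nucl. Phys. B \textbf{516} (1998).
\bibitem[Ma]{Ma} V. Mastropietro, \textit{Ising models with four spin interaction at criticality}, Comm. Math. Phys. \textbf{244} (2004).
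\bibitem[O]{O} Y. Ogata, \textit{A $\Z_2$-index of symmetry protected topological phases with time reversal symmetry for quantum spin chains}, Comm. Math. Phys. \textbf{374} (2020).
\bibitem[St]{St} Yu. Stroganov, \textit{A new calculation method for partition functions in some lattice models}, Phys. Lett. A \textbf{74} (1979).
\end{thebibliography}
\end{document}
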